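\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}

\theoremstyle{definition}
\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Con}[equation]{Conjecture}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eqr}[1]{(\ref{#1})}

\title[Critical values of $p$-harmonic functions]
{The critical values of $p$-harmonic functions in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A $p$-harmonic function need not be $C^2$ near its critical set, so Sard's theorem
does not apply to it. We prove that in dimension three the conclusion of Sard's theorem
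holds nonetheless, for every $1<p<\infty$. In fact, the critical values have dimension
strictly less than one. Thus almost every level set is a smooth surface, and the function is
constant on each component of its critical set.

We also prove that in dimension three every $p$-harmonic function has three weak
derivatives in $L^q_{\loc}$ for some $q>1$. In particular, it lies in $W^{2,2}_{\loc}$, as was
previously known for $p<5$. For $p>2$, the number of derivatives cannot be increased.

The main step is a cone property: near a critical point, the function varies by no more than
the mass of a measure that does not charge the critical set. This measure is locally finite
because of the Gauss--Bonnet theorem on the level sets.
\end{abstract}

\maketitle

\section{Introduction}

Solutions of degenerate elliptic equations tend to be smooth where the equation is
nondegenerate and to have limited regularity elsewhere. When a solution is used to sweep out
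space by its level sets, what matters most is whether a typical level set avoids the
degenerate points altogether. This paper answers that question for the $p$-Laplace equation
in dimension three.

Given $1<p<\infty$, a function $u\in W^{1,p}_{\loc}$ on a smooth Riemannian manifold $M^n$ is
\emph{$p$-harmonic} if it is a weak solution of
\begin{equation}
   \dv \left( |\nabla u|^{p-2}\, \nabla u \right)=0 \, .
\end{equation}
Such a function is $C^{1,\alpha}$, and it is smooth away from the \emph{critical set}
$\cZ=\{\nabla u=0\}$. The level sets of $p$-harmonic functions approximate inverse mean
curvature flow as $p\to 1$, \cite{Mo}, and they are used in place of that flow to prove
geometric inequalities. In this picture, the value of $u$ is time and the critical values
are the singular times.

Critical points do occur. The level sets of the potential of two disjoint balls change
topology, and they can only do so at a critical value. For each $p>2$, there is a
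$p$-harmonic saddle on $\RR^2$, smooth away from the origin and homogeneous of degree
\begin{equation}\label{e:saddle}
   \lambda_p=\frac{7p-6+\sqrt{p^2+12p-12}}{6\,(p-1)} \in \left( \tfrac43 , 2 \right) ;
\end{equation}
see \cite{Ar}, \cite{IM}. Extended trivially to $\RR^3$, it has a line of critical points,
along which it is not $C^2$. It has only one critical value. On the other hand, even a $C^2$
function on $\RR^3$ can have an entire interval of critical values, \cite{Wh}. Can this
happen for a $p$-harmonic function?

\vskip2mm
The main theorem says that it cannot:

\begin{Thm}\label{t:main}
For each $1<p<\infty$, there is $d=d(p)<1$ so that if $u$ is $p$-harmonic on a smooth
Riemannian $3$-manifold, then:
\begin{itemize}
\item For every compact set $F$, the set $u(\cZ\cap F)$ has upper Minkowski
dimension\footnote{That is, the $\epsilon$-neighborhood of $u(\cZ\cap F)$ has length
$O(\epsilon^{1-d'})$ for every $d'>d$.} at most $d$.
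\end{itemize}
In particular, the set of critical values of $u$ has measure zero.
\end{Thm}

The proof needs no information about the size of $\cZ$ itself. In particular, it does not use
unique continuation.

\vskip2mm
The same estimates give higher derivatives across the critical set.

\begin{Thm}\label{t:main2}
For each $1<p<\infty$, there is $q=q(p)>1$ so that every $u$ as in Theorem \ref{t:main}
satisfies:
\begin{enumerate}
\item[(A)] $u\in W^{3,q}_{\loc}$.
\item[(B)] $|\nabla^2 u|^2/|\nabla u|$, extended by zero to $\cZ$, is in $L^q_{\loc}$, and
$u\in W^{2,2q}_{\loc}$.
\end{enumerate}
\end{Thm}

The saddles show that (A) has the right number of derivatives. For $p>2$, they are not in
$W^{4,1}_{\loc}$, and they are in $W^{3,q}_{\loc}$ only when $q<2/(3-\lambda_p)$.

\vskip2mm
Theorem \ref{t:main} has the following consequences:

\begin{Cor}\label{c:main}
If $u$ is as in Theorem \ref{t:main}, then almost every level set contains no critical points
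and is a smooth embedded surface. Moreover, $u$ is constant on each connected subset of $\cZ$.
\end{Cor}

\begin{Cor}\label{c:main2}
If, in addition, $u$ is a proper map to an open interval, then its critical values form a
relatively closed set of measure zero. Over each complementary interval, the level sets are a
smooth family of closed surfaces.
\end{Cor}

In higher dimensions we get the following for a range of $p$ that includes all $p\leq 2$:

\begin{Thm}\label{t:higher}
Let $n\geq 4$ and $1<p<2+\frac{1}{n-2}$. There are $q>1$ and $\beta\in(0,1)$, depending on
$n$ and $p$, so that every $p$-harmonic function on a smooth Riemannian $n$-manifold satisfies
(A), (B) and
\begin{equation}
   \cH^{n-3-\beta}\left( \cZ\cap\{u=t\} \right)=0 \quad \text{for almost every } t \, .
\end{equation}
\end{Thm}

\subsection{Ingredients in the proof}

The strategy comes from the work of Colding and Minicozzi, \cite{CM}, on mean curvature flow
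with cylindrical singularities. They showed that nearby singular points satisfy a cone
condition
\begin{equation}\label{e:CM}
   |t(y)-t(x)|\leq \gamma \, |y-x|^2 \, ,
\end{equation}
where $\gamma\to 0$ with the scale. When the singular set has finite two-dimensional measure,
adding up \eqr{e:CM} over a cover shows that the singular times have measure zero. For a mean
convex flow in $\RR^3$ or $\RR^4$, this is Sard's theorem for the arrival time, a function that
need not be $C^2$.

The inputs to this argument are not available for $p$-harmonic functions. We have no
uniqueness of blowups and no dimension bound for $\cZ$, and the order of vanishing changes from
one critical point to another. In fact, the saddles show that $u(y)-u(x)$ need not be
$O(|y-x|^2)$ at a critical point $x$. We therefore let the solution choose the shape of the
cone. Put
\begin{equation}\label{e:W}
   W=|\nabla u|^{-\frac12}\, \nabla u \qquad \text{and} \qquad d\mu=|\nabla W|^2 \, dx \, ,
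\end{equation}
with $W=0$ on $\cZ$. In dimension three, $\mu$ scales exactly as $u$ does, and we will show
that
\begin{equation}\label{e:cone}
   |u(y)-u(x)|\leq C\, \mu \left( B_{2|y-x|}(x) \right) \quad \text{for } x\in \cZ \, .
\end{equation}
Local finiteness of $\mu$ takes the place of the measure bound in \cite{CM}, and the equality
$\mu(\cZ)=0$ takes the place of $\gamma\to 0$.

The difficulty is to show that $\mu$ is locally finite. Integration by parts produces the
Gauss curvature of the level sets, and for $p\geq 3$ this term cannot be absorbed pointwise.
However, only an \emph{upper} bound on its integral is needed. The maximum principle rules out
closed level surfaces in a ball, and then the Gauss--Bonnet theorem bounds the total curvature
from above by terms of lower order.

\subsection{Comparison with earlier work}

In the plane, a nonconstant $p$-harmonic function has isolated critical points, \cite{BI},
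\cite{Ma}, and its optimal regularity was found by Iwaniec and Manfredi, \cite{IM}. To our
knowledge, Sard's theorem was open for all $n\geq 3$ and $p\neq 2$. The geometric applications
in \cite{AFM}, \cite{AMMO} and \cite{CCLT} have to work around its absence. The closest result
that we know is due to Benatti, Pluda and Pozzetta, \cite{BPP}. They showed that almost every
level set of a $p$-capacitary potential is a curvature varifold and, in dimension three,
satisfies a weak form of the Gauss--Bonnet theorem.

Manfredi and Weitsman, \cite{MW}, proved that $p$-harmonic functions on $\RR^n$ are in
$W^{2,2}_{\loc}$ when $p<3+\frac{2}{n-2}$, that is, $p<5$ in $\RR^3$. We know of no earlier
proof for larger $p$. Extending work of Dong, Peng, Zhang and Zhou, \cite{DPZZ}, Sarsa,
\cite{Sa}, proved that $|\nabla u|^{\sigma-1}\nabla u\in W^{1,2}_{\loc}$ when
$\sigma>\frac{(p-1)(n-2)}{2(n-1)}$. Thus the Euclidean case of Proposition \ref{p:finite} below
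is known when $p<2+\frac{1}{n-2}$; the new case is $n=3$ and $p\geq 3$. Estimates for third
derivatives with $p$ near $2$ are in \cite{BSV}. Once (A) is known, the last sentence of
Theorem \ref{t:main} also follows from the Sard theorem for $W^{n,1}$ of Bourgain, Korobkov and
Kristensen, \cite{BKK}. The argument here does not pass through (A), and it gives $d<1$.

Combining a Bochner identity with the Gauss--Bonnet theorem on level sets goes back to Jezierski
and Kijowski, \cite{JK}, and Stern, \cite{St}. It was used for $p$-harmonic functions with
$p<3$ in \cite{AMMO} and \cite{CCLT}. Lemma \ref{l:GB} is a variant of Ilmanen's local
Gauss--Bonnet estimate, \cite{Il}, and the stopping radius in Section \ref{s:third} is a
regularity scale in the spirit of \cite{CN}. For bounds on singular times in other problems,
see \cite{KL} and \cite{FL} for Ricci flow, and \cite{FRS} and \cite{Ki} for the obstacle
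problem.

\vskip2mm
Our method does not give Sard's theorem when $n\geq 4$. We expect that it holds:

\begin{Con}
In every dimension, the critical values of a $p$-harmonic function have measure zero.
\end{Con}

\vskip2mm
Throughout the paper, we assume that
\begin{equation}\label{e:range}
   n=3 \text{ and } 1<p<\infty \, , \qquad \text{or} \qquad
   n\geq 4 \text{ and } 1<p<2+\tfrac{1}{n-2} \, .
\end{equation}
The positive constants $c$ and $C$ depend only on $n$ and $p$. We work in coordinates, where
balls, derivatives, norms and integrals are Euclidean unless they carry the subscript $g$. This
includes the definition \eqr{e:W}. The statements above do not depend on this choice, since the
Euclidean and Riemannian Hessians differ by $O(|\nabla u|)$. We write $\fint$ for an average and
$T_r(S)$ for the open $r$-neighborhood of a set $S$.

\section{Curvature of the level sets}

This section begins with the standard regularity theory. We then prove a one-sided bound for
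the total curvature of a surface in a ball and use it to show that $\mu$ is locally finite.

\subsection{Local estimates}

A smooth metric $g$ on $B_4\subset\RR^n$ is \emph{$\epsilon$-flat} if
$\|g_{ij}-\delta_{ij}\|_{C^3(B_4)}\leq \epsilon$. We always take $\epsilon\leq \frac{1}{10n}$.
Multiplying the metric by a constant does not change the equation. Hence, for any $\epsilon>0$,
each point of $M$ is the center of a chart where we may assume that $g$ is $\epsilon$-flat and
$\nabla u$ is bounded. If $r\leq 1$, then $y\mapsto u(x+ry)$ is $p$-harmonic for the metric
$g_{ij}(x+ry)$, which obeys the same bounds on its domain.

Let $u$ be $p$-harmonic for such a metric. We will use two known facts; see \cite{Di},
\cite{Le}, \cite{To}.
\begin{enumerate}
\item[(R1)] The function $u$ is smooth on $B_4\setminus\cZ$. There is $\alpha=\alpha(n,p)\in(0,1)$
so that if $r\leq 1$ and $B_{2r}(x)\subset B_4$, then\footnote{The references bound the left side
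in terms of the oscillation of $u$ on $B_{3r/2}(x)$, and the bound is linear because the equation
is homogeneous. The stated form follows from local boundedness, theorem 3.34 in \cite{HKM}, and
the Poincar\'e inequality.}
\begin{equation*}
   \sup_{B_r(x)}|\nabla u|+r^{\alpha}\, [\nabla u]_{C^{\alpha}(B_r(x))}
   \leq C\fint_{B_{2r}(x)}|\nabla u| \, .
\end{equation*}
\item[(R2)] Let $B$ be a ball with closure in $B_4$. For $\tau>0$, let $u_\tau$ minimize
$\int_B(|\nabla v|_g^2+\tau)^{p/2}\, dV_g$ with boundary values $u$. Then $u_\tau$ is smooth in
$B$. As $\tau\to 0$, it converges to $u$ in $C^1_{\loc}(B)$ and smoothly on compact subsets of
$B\setminus\cZ$.
\end{enumerate}

Where its gradient is nonzero, $v=u_\tau$ satisfies
\begin{equation}\label{e:nondiv}
   \left( g^{ij}+(m-1)\, \nu_g^i\, \nu_g^j \right)\left( v_{ij}-\Gamma_{ij}^k\, v_k \right)=0 \, ,
   \qquad m=1+(p-2)\, \frac{|\nabla v|_g^2}{|\nabla v|_g^2+\tau} \, ,
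\end{equation}
where $\nu_g$ is the unit normal to the level set in the metric $g$. Note that $m$ lies between
$1$ and $p-1$. Away from $\cZ$, the function $u$ satisfies the same equation with $m=p-1$. Both
$u$ and $u_\tau$ obey the maximum principle.

\subsection{Surfaces without closed components}

Fix a smooth, radial, nonincreasing cutoff function $\eta$ that is one on $B_1$ and zero outside
$B_{3/2}$. In the next lemma, $K$ is the Gauss curvature and $A$ is the second fundamental form.
The point is that the right side is only linear in $|A|$.

\begin{Lem}\label{l:GB}
If $\Sigma$ is a smooth properly embedded surface in $B_{7/4}\subset\RR^3$ with no compact
components, then
\begin{equation}
   \int_\Sigma \eta^2\, K\leq 4\int_\Sigma \eta\, |\nabla\eta|\, \left( |A|+1 \right) .
\end{equation}
\end{Lem}

\begin{proof}
For almost every $r\in(1,\frac32)$, the sphere $\partial B_r$ is transverse to $\Sigma$. In that
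case, $\Sigma_r=\Sigma\cap\overline{B_r}$ is a compact surface whose boundary $\gamma_r$ is a
finite union of closed curves. Every component of $\Sigma_r$ has nonempty boundary, so
$\chi(\Sigma_r)$ is at most the number of these curves. Let $\vec k$ be the curvature vector of
$\gamma_r$ in $\RR^3$. By Fenchel's theorem, each curve has $\int|\vec k|\geq 2\pi$. The geodesic
curvature is at most $|\vec k|$ in absolute value, so the Gauss--Bonnet theorem gives
\begin{equation}\label{e:GB1}
   \int_{\Sigma_r}K\leq 2\pi\, \chi(\Sigma_r)+\int_{\gamma_r}|\vec k|
   \leq 2\int_{\gamma_r}|\vec k| \, .
\end{equation}
The normal plane of $\gamma_r$ is spanned by the unit normal $\nu$ of $\Sigma$ and by $x/r$. The
sine of the angle between these two vectors is $\left|\nabla^\Sigma|x|\right|$. Since
$|\langle\vec k,\nu\rangle|\leq|A|$ and $|\langle\vec k,x/r\rangle|=1/r\leq 1$, we get
\begin{equation}\label{e:GB2}
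   |\vec k|\, \left|\nabla^\Sigma|x|\right|\leq|A|+1 \, .
\end{equation}
Now multiply \eqr{e:GB1} by $-(\eta^2)'(r)\geq 0$ and integrate in $r$. The left side becomes
$\int_\Sigma\eta^2K$. The coarea formula on $\Sigma$ and \eqr{e:GB2} bound the right side as
claimed.
\end{proof}

\subsection{The measure is locally finite}

The differential of $\xi\mapsto|\xi|^{-1/2}\xi$ has eigenvalues $|\xi|^{-1/2}$ and
$\frac12|\xi|^{-1/2}$. Hence
\begin{equation}\label{e:compare}
   |W|^2=|\nabla u| \qquad\text{and}\qquad
   |\nabla W|^2\leq\frac{|\nabla^2u|^2}{|\nabla u|}\leq 4\, |\nabla W|^2
   \quad\text{on } B_4\setminus\cZ \, .
\end{equation}

The next proposition is the main estimate of this section.

\begin{Pro}\label{p:finite}
There is $\epsilon_0=\epsilon_0(n,p)>0$ so that if $u$ is $p$-harmonic for an
$\epsilon_0$-flat metric, then $W\in W^{1,2}_{\loc}(B_4)$ and $\mu(\cZ)=0$. Moreover, if
$r\leq 1$ and $B_{2r}(x)\subset B_4$, then
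\begin{equation}\label{e:finite}
   \mu(B_r(x))\leq C\, r^{-2}\int_{B_{2r}(x)}|\nabla u| \, .
\end{equation}
\end{Pro}

\begin{proof}
Rescale so that $B_{2r}(x)=B_2$, and let $v=u_\tau$ be given by (R2) on $B_{7/4}$. Put
$G=|\nabla v|$. Where $G>0$, put $\nu=\nabla v/G$ and $N=\nabla^2v/G$, and split $N$ into three
pieces:
\begin{itemize}
\item $A$ is the restriction of $N$ to $\nu^\perp$, and $H$ is the trace of $A$.
\item $a$ is the part of the vector $N\nu$ orthogonal to $\nu$.
\item $h=\langle N\nu,\nu\rangle$.
\end{itemize}
Thus $A$ and $H$ are the second fundamental form and mean curvature of the level set, and
$|N|^2=|A|^2+2|a|^2+h^2$. Integrals involving these quantities are taken over $\{G>0\}$. We will
show that
\begin{equation}\label{e:goal}
   I\equiv\int\eta^2\, G\, |N|^2\leq C\int_{B_{3/2}}G \, ,
\end{equation}
where $C$ does not depend on $\tau$.

Since $|g_{ij}-\delta_{ij}|$, $|\nu_g-\nu|$ and $|\Gamma_{ij}^k|$ are at most $C\epsilon_0$,
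equation \eqr{e:nondiv} gives $|H+m\, h|\leq C\epsilon_0\, (|N|+1)$. For small $\epsilon_0$, it
follows that
\begin{align}
   |N|^2&\leq C\left( |A|^2+|a|^2+1 \right) , \label{e:alg1}\\
   \left| H\, h+H^2/m \right|&\leq C\epsilon_0\left( |N|^2+1 \right) . \label{e:alg2}
\end{align}

{\it An integral identity}: The smooth vector field $Y=\Delta v\, \nabla v-\nabla^2v\, \nabla v$
has divergence $(\Delta v)^2-|\nabla^2v|^2$. Given $\delta>0$, put $G_\delta=\sqrt{G^2+\delta}$.
Where $G>0$, we have
\begin{gather*}
   Y=G^2\, (H\nu-a) \, ,\qquad \nabla G_\delta=\frac{G^2}{G_\delta}\, (h\, \nu+a) \, ,\\
   \dv Y=G^2\left( H^2-|A|^2+2Hh-2|a|^2 \right) .
\end{gather*}
Therefore $\dv(Y/G_\delta)=-G^2\, Q_\delta/G_\delta$ there, with
\begin{equation}
   Q_\delta=|A|^2-H^2+\left( 2-\frac{G^2}{G_\delta^2} \right)\left( |a|^2-H\, h \right) .
\end{equation}
The Hessian of $v$ vanishes almost everywhere on $\{G=0\}$, and so does $\dv(Y/G_\delta)$. The
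divergence theorem now gives
\begin{equation}\label{e:identity}
   \int\eta^2\, \frac{G^2}{G_\delta}\, Q_\delta
   =2\int\eta\, \frac{G^2}{G_\delta}\, \langle H\nu-a,\nabla\eta\rangle \, .
\end{equation}

The factor $2-G^2/G_\delta^2$ lies in $[1,2]$, so \eqr{e:alg2} implies that
\begin{equation*}
   Q_\delta\geq|A|^2-\left( 1-\tfrac1m \right)H^2+|a|^2-C\epsilon_0\left( |N|^2+1 \right) .
\end{equation*}
Fix $m_0$ with $1\leq m_0<\frac{n-1}{n-2}$, so that $(n-1)(1-\frac{1}{m_0})<1$. It will be chosen
in terms of $n$ and $p$ below. Using $H^2\leq(n-1)|A|^2$ and \eqr{e:alg1}, we get for small
$\epsilon_0$ that
\begin{equation}\label{e:pointwise}
   Q_\delta\geq c\, |N|^2-C \qquad\text{wherever } m\leq m_0 \, .
\end{equation}

{\it Proof of \eqr{e:goal} when $p<2+\frac{1}{n-2}$}: Take $m_0=\max\{1,p-1\}$. Then
\eqr{e:pointwise} holds on all of $\{G>0\}$. Insert it in \eqr{e:identity}, absorb the right side
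with the Cauchy--Schwarz inequality, and let $\delta\to 0$.

{\it Proof of \eqr{e:goal} when $n=3$ and $p\geq 3$}: We first check that $I$ is finite. Take
$m_0=\frac32$. By the formula for $m$, there is $G_0>0$, depending on $\tau$, so that $m\leq m_0$
where $G\leq G_0$. The tensor $N$ is bounded on $\overline{B_{3/2}}\cap\{G\geq G_0\}$, and the
right side of \eqr{e:identity} is at most $C\int_{B_{3/2}}|\nabla^2v|$. Thus \eqr{e:pointwise}
bounds $\int\eta^2G^2|N|^2/G_\delta$ independently of $\delta$, and $I<\infty$ by monotone
convergence.

We can now let $\delta\to 0$ in \eqr{e:identity} by dominated convergence. The level sets have
Gauss curvature $K=\frac12(H^2-|A|^2)$, so
\begin{equation}\label{e:limit}
   \int\eta^2\, G\left( |a|^2-H\, h-2K \right)=2\int\eta\, G\, \langle H\nu-a,\nabla\eta\rangle \, .
\end{equation}
Define
\begin{gather*}
   J=\int\eta^2\, G\left( |a|^2+\frac{H^2}{m} \right) ,\qquad \cK=2\int\eta^2\, G\, K \, ,\\
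   \cE=\epsilon_0\, I+\int_{B_{3/2}}G\, (\eta\, |N|+1) \, .
\end{gather*}
Equations \eqr{e:limit} and \eqr{e:alg2} give
\begin{equation}\label{e:JK}
   |J-\cK|\leq C\, \cE \, .
\end{equation}

Since $v$ is smooth, almost every $t$ is a regular value of $v$. For such $t$, the surface
$\Sigma_t=\{v=t\}$ has no compact component. Indeed, a compact component would bound a domain in
$B_{7/4}$. The maximum principle would make $v$ constant on this domain, and $t$ would not be a
regular value. Lemma \ref{l:GB} and the coarea formula therefore give
\begin{equation}\label{e:Kupper}
   \cK=2\int_{\RR}\int_{\Sigma_t}\eta^2K\, dt
   \leq 8\int\eta\, |\nabla\eta|\, G\, (|A|+1)\leq C\, \cE \, .
\end{equation}
Because $J\geq 0$, the bounds \eqr{e:JK} and \eqr{e:Kupper} imply that $J+|\cK|\leq C\cE$. Using
$|A|^2=H^2-2K$ and $1\leq m\leq p-1$, we get
\begin{equation*}
   \int\eta^2\, G\left( |A|^2+|a|^2 \right)\leq(p-1)\, J-\cK\leq C\, \cE \, .
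\end{equation*}
By \eqr{e:alg1}, it follows that $I\leq C\cE$. Since $I$ is finite, we can take $\epsilon_0$ small
and use the Cauchy--Schwarz inequality to get \eqr{e:goal}.

{\it Passing to the limit}: Let $\tau\to 0$ in \eqr{e:goal}. By (R2), Fatou's lemma and
\eqr{e:compare},
\begin{equation*}
   \int_{B_1\setminus\cZ}|\nabla W|^2\leq C\int_{B_2}|\nabla u| \, .
\end{equation*}
Let $\zeta$ be a smooth function that is zero on $[0,1]$ and one on $[2,\infty)$. The maps
$\zeta(|W|/\delta)\, W$ are smooth and converge uniformly to $W$ as $\delta\to 0$. Their gradients
vanish on $\cZ$. Off $\cZ$, the gradients are bounded by $C|\nabla W|$ and converge pointwise to
$\nabla W$. Hence $W\in W^{1,2}(B_1)$, its gradient vanishes almost everywhere on $\cZ$, and
\eqr{e:finite} holds.
\end{proof}

\section{A cone property at critical points}

In this section, $u$ is $p$-harmonic for an $\epsilon_0$-flat metric. We show that on each ball
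either the equation is nondegenerate or $W$ varies by a definite fraction of its size. At a
critical point the second alternative holds on every scale, and this gives \eqr{e:cone}.

\subsection{Nondegenerate scales}

Put $s=\frac{2n}{n+2}\in(1,2)$. We measure the size and the variation of $W$ on a ball by
\begin{equation}
   \Lambda(x,r)=\left( \fint_{B_r(x)}|W|^2 \right)^{\frac12} \quad\text{and}\quad
   \Theta(x,r)=r\left( \fint_{B_r(x)}|\nabla W|^s \right)^{\frac1s} .
\end{equation}

\begin{Lem}\label{l:dich}
There is $\kappa=\kappa(n,p)>0$ with the following property. Suppose that $r\leq 1$ and
$B_{2r}(x)\subset B_4$, and write $\Lambda=\Lambda(x,2r)$ and $\Theta=\Theta(x,2r)$. If
$\Lambda>0$ and $\Theta\leq\kappa\, \Lambda$, then:
\begin{enumerate}
\item $\frac12\Lambda^2\leq|\nabla u|\leq 2\Lambda^2$ on $B_r(x)$.
\item $|\nabla^3u|+|\nabla W|^2\leq C\, r^{-2}\Lambda^2$ on $B_{r/2}(x)$.
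\item $|\nabla W|\leq C\, r^{-1}\Theta+C\, \Lambda$ on $B_{r/2}(x)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Put $\tilde u(y)=u(x+ry)/(r\Lambda^2)$ and let $\tilde W(y)=W(x+ry)/\Lambda$ be the corresponding
field. Then $\fint_{B_2}|\tilde W|^2=1$. If $W_0$ is the average of $\tilde W$ on $B_2$, the
Sobolev--Poincar\'e inequality gives
\begin{equation*}
   1-|W_0|^2=\fint_{B_2}|\tilde W-W_0|^2\leq C\, \kappa^2 \, .
\end{equation*}
By (R1), $\nabla\tilde u$ is bounded in $C^\alpha(B_1)$, so $\tilde W$ is bounded in
$C^{\alpha/2}(B_1)$. A function that is bounded in $C^{\alpha/2}(B_1)$ and small in $L^2(B_1)$ is
uniformly small. Thus $\tilde W$ is uniformly close to $W_0$ on $B_1$ when $\kappa$ is small. This
proves (1).

By (1) and \eqr{e:nondiv}, $\tilde u$ solves a uniformly elliptic equation
$a^{ij}\tilde u_{ij}=b$ on $B_1$ with $\|a^{ij}\|_{C^\alpha}\leq C$ and
$\|b\|_{C^\alpha}\leq Cr$. The factor $r$ comes from the Christoffel symbols of the rescaled
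metric. The Schauder estimates, \cite{GT}, bound $\nabla^2\tilde u$ in $C^\alpha$ in the interior.
The coefficients and $b$ are then bounded in $C^{1,\alpha}$, and a second application bounds
$\nabla^3\tilde u$ on $B_{1/2}$. Scaling back gives (2).

For any affine function $\ell$, the difference $\tilde u-\ell$ solves the same linear equation.
Choose $\ell$ so that $\tilde u-\ell$ and its gradient have average zero on $B_1$. The interior
estimates and two applications of the Poincar\'e inequality give
\begin{equation*}
   \sup_{B_{1/2}}|\nabla^2\tilde u|\leq C\int_{B_1}|\tilde u-\ell|+C\, r
   \leq C\int_{B_1}|\nabla^2\tilde u|+C\, r \, .
\end{equation*}
On $B_1$, $|\nabla^2\tilde u|$ and $|\nabla\tilde W|$ are comparable by (1) and \eqr{e:compare}.
H\"older's inequality then gives $\sup_{B_{1/2}}|\nabla\tilde W|\leq C\, \Theta/\Lambda+Cr$, which
is (3).
\end{proof}

\subsection{The cone property}

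\begin{Pro}\label{p:cone}
If $x\in\cZ$, $r\leq 1$ and $B_{2r}(x)\subset B_4$, then
\begin{equation}\label{e:conen}
   r^{n-2}\sup_{B_r(x)}|\nabla u|\leq C\, \mu(B_{2r}(x)) \, .
\end{equation}
In particular, \eqr{e:cone} holds when $n=3$.
\end{Pro}

\begin{proof}
We may assume that $\Lambda(x,2r)>0$. Conclusion (1) of Lemma \ref{l:dich} fails at $x$, so
$\Theta(x,2r)>\kappa\, \Lambda(x,2r)$. By (R1) and H\"older's inequality,
\begin{equation*}
   \sup_{B_r(x)}|\nabla u|\leq C\, \Lambda^2(x,2r)\leq C\, \Theta^2(x,2r)
   \leq C\, r^{2-n}\, \mu(B_{2r}(x)) \, . \qedhere
\end{equation*}
\end{proof}

The next corollary is not needed later. With $\lambda=2$, it shows that a pointwise form of the
vanishing cone condition \eqr{e:CM} holds off a set of zero area.

\begin{Cor}\label{c:order}
If $n=3$ and $\lambda>1$, then $u(y)-u(x)=o(|y-x|^\lambda)$ at $\cH^\lambda$-almost every
$x\in\cZ$.
\end{Cor}

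\begin{proof}
Since $\mu$ is a Radon measure with $\mu(\cZ)=0$, we have $\mu(B_r(x))=o(r^\lambda)$ at
$\cH^\lambda$-almost every $x\in\cZ$; see theorem 2.56 in \cite{AFP}. Now use \eqr{e:cone}.
\end{proof}

\section{The critical set of a $p$-harmonic function}

We now add up the cone property over a cover of the critical set, as in section 4 of \cite{CM}.
This shows that the critical values have measure zero. We then show that the sums become small
uniformly over all solutions, and iterate this to lower the dimension.

\subsection{Vanishing}

A set is \emph{$r$-separated} if distinct points in it are at distance at least $r$. Put
\begin{equation}
   \omega(x,r)=r^{n-2}\sup_{B_{4r}(x)}|\nabla u| \, .
\end{equation}
Thus $u(\overline{B_r(x)})$ is an interval with
\begin{equation}\label{e:length}
   \text{length of } u(\overline{B_r(x)})\leq 2\, r^{3-n}\, \omega(x,r) \, .
\end{equation}
For $r\leq\frac18$, let $S_u(r)$ be the supremum of $\sum_i\omega(x_i,r)$ over all $r$-separated
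subsets $\{x_i\}$ of $\cZ\cap\overline{B_1}$. An empty sum is zero.

\begin{Lem}\label{l:vanish}
If $u$ is $p$-harmonic for an $\epsilon_0$-flat metric, then
\begin{equation}\label{e:Sbound}
   S_u(r)\leq C\, \mu\left( T_{8r}(\cZ\cap\overline{B_1}) \right) .
\end{equation}
In particular, $S_u(r)\to 0$ as $r\to 0$.
\end{Lem}

\begin{proof}
Proposition \ref{p:cone} gives $\omega(x_i,r)\leq C\mu(B_{8r}(x_i))$. The balls $B_{8r}(x_i)$ have
bounded overlap, so \eqr{e:Sbound} follows. The neighborhoods in \eqr{e:Sbound} decrease to the
compact set $\cZ\cap\overline{B_1}$. By Proposition \ref{p:finite}, they have finite measure and
their intersection has measure zero.
\end{proof}

When $n=3$, applying \eqr{e:length} to a maximal $r$-separated set shows that
$u(\cZ\cap\overline{B_1})$ has measure at most $2S_u(r)$. Thus Lemma \ref{l:vanish} already gives
Sard's theorem.

\subsection{The vanishing is uniform}

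\begin{Pro}\label{p:uniform}
There are $\epsilon_1\in(0,\epsilon_0]$ and $\theta\in(0,\frac18]$, depending only on $n$ and $p$,
so that if $u$ is $p$-harmonic for an $\epsilon_1$-flat metric, then
\begin{equation}
   S_u(\theta)\leq\tfrac12\, \sup_{B_4}|\nabla u| \, .
\end{equation}
\end{Pro}

\begin{proof}
Suppose not. For all large $j$, there is then a function $u_j$ that is $p$-harmonic for a
$\frac1j$-flat metric and has
\begin{equation*}
   u_j(0)=0 \, ,\qquad \sup_{B_4}|\nabla u_j|=1 \, ,\qquad S_{u_j}(1/j)>\tfrac12 \, .
\end{equation*}
By (R1), a subsequence converges in $C^1_{\loc}(B_4)$ to a function $u$ that is $p$-harmonic for
the Euclidean metric. Let $Z_j$ and $Z$ be the sets of critical points of $u_j$ and $u$ in
$\overline{B_1}$, and let $\mu_j$ be the measure associated to $u_j$. Every limit of points
$z_j\in Z_j$ lies in $Z$.

Fix $r\leq\frac18$ and let $\{y_k\}$ be a maximal $r$-separated subset of $Z$. The balls $B_r(y_k)$
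cover $Z$, so the balls $B_{2r}(y_k)$ cover $T_{8/j}(Z_j)$ when $j$ is large. By \eqr{e:Sbound}
and \eqr{e:finite},
\begin{equation*}
   \tfrac12<S_{u_j}(1/j)\leq C\sum_k\mu_j(B_{2r}(y_k))
   \leq C\sum_kr^{n-2}\sup_{B_{4r}(y_k)}|\nabla u_j| \, .
\end{equation*}
Letting $j\to\infty$ gives $\frac12\leq C\, S_u(r)$, where $C$ does not depend on $r$. This
contradicts Lemma \ref{l:vanish} when $r$ is small.
\end{proof}

\begin{Cor}\label{c:cover}
Suppose that $u$ is $p$-harmonic for an $\epsilon_1$-flat metric and that
$\omega_0=\sup_{B_4}|\nabla u|$ is finite. Put $L=(3/\theta)^n$. For each $k\geq 0$, there is a
family $X_k$ of at most $L^k$ points so that:
\begin{itemize}
\item The closed balls of radius $\theta^k$ centered at these points cover
$\cZ\cap\overline{B_1}$.
\item $\sum_{x\in X_k}\omega(x,\theta^k)\leq 2^{-k}\, \omega_0$.
\end{itemize}
\end{Cor}

\begin{proof}
Start with $X_0=\{0\}$. Suppose that $x\in X_k$ and $B_{4\theta^k}(x)\subset B_4$. Replace $x$ by a
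maximal $\theta^{k+1}$-separated subset $\{x_i\}$ of $\cZ\cap\overline{B_{\theta^k}(x)}$. This
subset has at most $L$ points, and $B_{4\theta^{k+1}}(x_i)\subset B_{4\theta^k}(x)$. Proposition
\ref{p:uniform}, applied to $y\mapsto\theta^{-k}u(x+\theta^ky)$, gives
\begin{equation*}
   \sum_i\omega(x_i,\theta^{k+1})\leq\tfrac12\, \omega(x,\theta^k) \, .
\end{equation*}
Let $X_{k+1}$ consist of all the new points.
\end{proof}

\subsection{The set of critical values}

\begin{proof}[Proof of Theorem \ref{t:main}]
A compact set is covered by the unit balls of finitely many charts as in Corollary \ref{c:cover}.
It therefore suffices to consider $u(\cZ\cap\overline{B_1})$ in one of them. Since $n=3$,
Corollary \ref{c:cover} and \eqr{e:length} cover this set by at most $L^k$ intervals of total
length at most $2^{1-k}\omega_0$. If $\epsilon=(2L)^{-k}$, then its $\epsilon$-neighborhood has
length at most
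\begin{equation*}
   2^{1-k}\, \omega_0+2\, \epsilon\, L^k=2\, (\omega_0+1)\, \epsilon^{1-d} \, ,\qquad
   \text{where } d=\frac{\log L}{\log(2L)}<1 \, .
\end{equation*}
This holds for every $k$, so the upper Minkowski dimension is at most $d$. Finally, $M$ is a
countable union of compact sets, so $u(\cZ)$ has measure zero.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{c:main} and \ref{c:main2}]
The function $u$ is smooth off $\cZ$, so its regular level sets are smooth embedded surfaces. The
image of a connected subset of $\cZ$ is a connected set of measure zero, hence a single point. If
$u$ is proper, then $u(\cZ)$ is relatively closed. Over each complementary interval, $u$ is a
smooth proper submersion, and the flow of $\nabla_gu/|\nabla u|_g^2$ carries its level sets to one
another.
\end{proof}

\section{Third derivatives}\label{s:third}

This section uses only Proposition \ref{p:finite} and Lemma \ref{l:dich}. We show first that
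$\nabla W$ is better than square integrable, and then that a maximal function of $\nabla W$
controls $\nabla^3u$ pointwise. Throughout, $u$ is $p$-harmonic for an $\epsilon_0$-flat metric
and $\Lambda_0=\sup_{B_4}|W|$ is finite.

\begin{Lem}\label{l:gehring}
There is $q=q(n,p)>1$ so that $\nabla W\in L^{2q}_{\loc}(B_4)$.
\end{Lem}

\begin{proof}
We claim that if $r\leq 1$ and $B_{2r}(x)\subset B_4$, then
\begin{equation}\label{e:RH}
   \left( \fint_{B_{r/2}(x)}|\nabla W|^2 \right)^{\frac12}
   \leq C\left( \fint_{B_{2r}(x)}|\nabla W|^s \right)^{\frac1s}+C\, \Lambda_0 \, .
\end{equation}
This is trivial if $\Lambda(x,2r)=0$. Otherwise, if $\Theta(x,2r)\leq\kappa\Lambda(x,2r)$, it
follows from (3) in Lemma \ref{l:dich}. In the remaining case, \eqr{e:finite} bounds the left side
by $Cr^{-1}\Lambda(x,2r)\leq C\kappa^{-1}r^{-1}\Theta(x,2r)$. This proves the claim.

Since $s<2$, \eqr{e:RH} is a reverse H\"older inequality with a bounded inhomogeneous term. By
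Gehring's lemma in its local form (see chapter 6 of \cite{Gi}), it implies that
$\nabla W\in L^{2q}_{\loc}$ for some $q>1$ depending only on $n$, $s$ and $C$.
\end{proof}

For $x\in B_1$, define the maximal function
\begin{equation}
   \Phi(x)=\sup_{0<r\leq 2}\left( \fint_{B_r(x)}|\nabla W|^s \right)^{\frac1s} .
\end{equation}
Since $\nabla W\in L^{2q}(B_3)$ and $2q>s$, the Hardy--Littlewood theorem gives
$\Phi\in L^{2q}(B_1)$.

\begin{Lem}\label{l:max}
At each $x\in B_1\setminus\cZ$, we have
\begin{equation}\label{e:max}
   |\nabla^3u|+\frac{|\nabla^2u|^2}{|\nabla u|}\leq C\left( \Phi^2+\Lambda_0^2 \right) .
\end{equation}
\end{Lem}

\begin{proof}
The ratio $\Theta(x,2r)/\Lambda(x,2r)$ is continuous for $r\in(0,1]$. It tends to zero as
$r\to 0$, since $W$ is smooth and nonzero near $x$. Let $r$ be the first radius at which the ratio
equals $\kappa$, and put $r=1$ if there is no such radius. In either case, Lemma \ref{l:dich}
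applies. By (2) there and \eqr{e:compare}, the left side of \eqr{e:max} is at most
$Cr^{-2}\Lambda^2(x,2r)$. In the first case this equals
$C\kappa^{-2}r^{-2}\Theta^2(x,2r)\leq C\Phi^2(x)$. In the second it is at most $C\Lambda_0^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main2}]
It suffices to work on the unit ball of a chart. Lemma \ref{l:gehring} and \eqr{e:compare} give the
first part of (B). The second part follows because $\nabla u=|W|\, W$ and $W$ is bounded.

For (A), we must check that the distributional third derivatives have no singular part on $\cZ$.
With $\zeta$ as in the proof of Proposition \ref{p:finite}, put
$P_\delta(\xi)=\zeta(|\xi|/\delta)\, \xi$. Then $|DP_\delta(\xi)|\leq C$ and
$|D^2P_\delta(\xi)|\leq C/|\xi|$, uniformly in $\delta$. The maps $P_\delta(\nabla u)$ are smooth,
vanish near $\cZ$, and converge uniformly to $\nabla u$ as $\delta\to 0$. By Lemma \ref{l:max},
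\begin{equation*}
   \left| \nabla^2\big( P_\delta(\nabla u) \big) \right|\leq C\left( \Phi^2+\Lambda_0^2 \right)
   \quad\text{on } B_1 \, .
\end{equation*}
The right side is in $L^q(B_1)$ and $q>1$. Hence $\nabla u\in W^{2,q}(B_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:higher}]
The proof of (A) and (B) just given applies whenever \eqr{e:range} holds. For the last claim, work
in a chart as in Corollary \ref{c:cover}, and choose $\beta\in(0,1)$ with $\theta^{-\beta}<2$. Let
$n_k(t)$ be the number of $x\in X_k$ with $t\in u(\overline{B_{\theta^k}(x)})$. By \eqr{e:length}
and Corollary \ref{c:cover},
\begin{equation*}
   \int_{\RR}\sum_k\theta^{k(n-3-\beta)}\, n_k(t)\, dt
   \leq 2\, \omega_0\sum_k\left( \frac{\theta^{-\beta}}{2} \right)^k<\infty \, .
\end{equation*}
Thus $\theta^{k(n-3-\beta)}\, n_k(t)\to 0$ for almost every $t$. The set
$\cZ\cap\overline{B_1}\cap\{u=t\}$ is covered by $n_k(t)$ balls of radius $\theta^k$, so it has
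$\cH^{n-3-\beta}$ measure zero for these $t$. Countably many such charts cover $M$.
\end{proof}

\end{document}
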